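\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,ruled]{algorithm2e}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\SetKwInOut{Input}{Input}
\SetKwInOut{Output}{Output}

\newcommand{\LP}{\mathtt{LP}}
\newcommand{\Grow}{\mathtt{Grow}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\bp}{\bar p}
\newcommand{\bq}{\bar q}

\title{Breaking the Cubic Barrier for Vertex-Connectivity Network Design\\ by Vertex Sampling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the vertex-connectivity survivable network design problem (VC-SNDP), one seeks a cheapest subgraph that joins given pairs of terminals by prescribed numbers of internally vertex-disjoint paths. With $\tau$ terminals and requirements at most $k$, the best approximation ratio known has been the $O(k^3\log\tau)$ of Chuzhoy and Khanna (FOCS 2009). Their algorithm samples terminals at rate $1/k$, and one of its three factors of $k$ pays for a union bound over all separators.

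We show that this factor can be replaced by logarithms. For arbitrary graphs, edge costs and requirements, we obtain:
\begin{enumerate}
\item A deterministic $O(k^2\log k\log^2\tau)$-approximation for VC-SNDP.
\item A deterministic $O(kd\log k\log^2\tau)$-approximation when each terminal lies in at most $d$ demand pairs. For disjoint pairs, this ratio is nearly linear in $k$.
\end{enumerate}
Both guarantees hold against the natural linear program, and so bound its integrality gap.

Our approach resembles the analysis of vertex sampling that Khanna, Li and Putterman developed for hypergraph sparsification. The new ingredients are (a) a polynomial-size family of \emph{containers}, fixed before sampling, that takes the place of the exponentially many separators, and (b) an uncrossing argument that lets all demands isolated by one sample be charged \emph{collectively} to the optimum.
\end{abstract}

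\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Building a cheap network that tolerates failures is one of the oldest themes in approximation algorithms. In the \emph{survivable network design problem}, we are given an undirected graph $G=(V,E)$, possibly with parallel edges, with costs $c_e\ge0$. We are also given \emph{demands}, which are pairs $\{s,t\}$ of distinct vertices with integer requirements $1\le r(s,t)\le k$. The goal is a cheapest $H\subseteq E$ that contains $r(s,t)$ disjoint $s$--$t$ paths for every demand. The vertices that occur in demands are the \emph{terminals}, and we write $\tau$ for their number.

When the paths need only be edge-disjoint, the problem is well understood. The primal-dual method gives ratio $2$ for $k=1$ \cite{AKR95,GW95} and $O(\log k)$ in general \cite{GGPSTW94}, and Jain \cite{Jain01} obtained ratio $2$ for all $k$. Fleischer, Jain and Williamson \cite{FJW06} and Cheriyan, Vempala and Vetta \cite{CVV06} extended the ratio $2$ to \emph{element connectivity}, where paths may share terminals but no edges and no other vertices. All of these results rest on \emph{uncrossing}: two violated cuts can be exchanged for two violated cuts that do not cross.

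Uncrossing fails in the vertex-connectivity version (VC-SNDP), where the paths must be internally vertex-disjoint. The reason is that a terminal of one demand may lie in a separator of another. The problem is indeed harder: Chakraborty, Chuzhoy and Khanna \cite{CCK08} showed that it is hard to approximate within $k^{\Omega(1)}$. For the \emph{rooted} case, in which all demands share a terminal, Nutov \cite{Nut12} gave an $O(k\log k)$-approximation.

\subsection{Sampling Terminals, and the Cubic Barrier}

For general demands, Chuzhoy and Khanna \cite{CK12} gave an $O(k^3\log\tau)$-approximation. They repeatedly sample a set $S$ of terminals at rate about $1/k$, and solve the element-connectivity problem for the demands inside $S$. A sample takes care of a demand $\{s,t\}$ and a separator $X$ if $s,t\in S$ and $S\cap X=\emptyset$, which has probability $\Omega(1/k^2)$. There are up to $\tau^{k+1}$ relevant triples $(s,t,X)$, so $O(k^2\cdot k\log\tau)$ samples suffice.

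A cleverer choice of samples does not help this argument. A family of sets that takes care of all triples is a cover-free family, and for large $\tau$ it must have $\Omega(k^3\log\tau/\log k)$ members \cite{SWZ00}. To the best of our knowledge, no other approach has lowered the exponent $3$ either. This leaves a basic question:
\begin{center}
\emph{Can VC-SNDP be approximated with a subcubic dependence on $k$?}
\end{center}

\subsection{Our Contributions}

\paragraph{A Nearly Quadratic Approximation.}
We answer this question affirmatively. Throughout, the instance is assumed to be feasible, and $\log x$ stands for $\max\{1,\log_2x\}$. We write $\LP$ for the value of the standard cut relaxation, recalled in Section~\ref{sec:lp}.

\begin{theorem}\label{thm:main}
Consider a VC-SNDP instance with $\tau$ terminals and requirements at most $k$, in which every terminal lies in at most $d$ demands. A deterministic polynomial-time algorithm finds a feasible solution of cost
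\[
O\big(k\cdot\min\{k,d\}\cdot\log k\cdot\log^2\tau\big)\cdot\LP .
\]
In particular, VC-SNDP has an $O(k^2\log k\log^2\tau)$-approximation, and the same bound holds for the integrality gap.
\end{theorem}

The algorithm uses only minimum cuts and shortest paths, and does not solve the linear program. Table~\ref{tab} compares it with earlier work. Our general ratio beats that of \cite{CK12} by a factor $k/(\log k\log\tau)$. For $k=O(\log\tau\log\log\tau)$ it gives no improvement, and we do not obtain a ratio that depends on $k$ alone.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{||c c c c||}
\hline
Work & Connectivity & Demands & Ratio\\
\hline\hline
\cite{Jain01} & Edge & General & $2$\\ \hline
\cite{FJW06,CVV06} & Element & General & $2$\\ \hline
\cite{Nut12} & Vertex & Rooted & $O(k\log k)$\\ \hline
\cite{CK12} & Vertex & General & $O(k^3\log\tau)$\\ \hline
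\textbf{This work} & Vertex & General & $O(k^2\log k\log^2\tau)$\\ \hline
\textbf{This work} & Vertex & At most $d$ per terminal & $O(kd\log k\log^2\tau)$\\ \hline
\end{tabular}
\caption{Approximation ratios for survivable network design with edge costs.}\label{tab}
\end{table}

\paragraph{Vertex Sampling against a Fixed Certificate.}
One motivation for our question is the work of Khanna, Li and Putterman \cite{KLP25}, who reduce spectral sparsification of rank-$r$ hypergraphs to ordinary graphs by sampling vertices at rate $1/r$. Our analysis shares three features with theirs. First, a sample is never asked to be good for all cuts or potentials, but only for a small certificate that is determined before the sample is drawn. Second, the samples make progress one level at a time, through logarithmically many levels. Third, many potential functions are charged to the graph jointly, as in their notion of collective energy. We use none of their theorems. Our certificates, levels and potentials are built from minimum vertex cuts.

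\paragraph{Ideas We Use.}
Sampling terminals for VC-SNDP is due to \cite{CK12}. Assadi and Shah \cite{AS23} saved a similar factor of $k$ for vertex-connectivity certificates in streams, by a different argument. The order in which we augment connectivity is that of \cite{GGPSTW94}. Growing minimal violated cuts in phases, while watching for terminals on the boundaries of their maximal extensions, follows Kortsarz and Nutov \cite{KN05} and especially Nutov's rooted algorithm \cite{Nut12}. Charging paths to disjoint balls is a standard device for Steiner problems \cite{IW91,AKR95,GW95}.

\section{Technical Overview}

This section is informal. All definitions are given precisely in Section~\ref{sec:prelim}.

\subsection{A Level-by-Level Framework}

Let $\lambda_H(s,t)$ be the maximum number of internally vertex-disjoint $s$--$t$ paths in $H$. In each of $k$ steps, we raise $\lambda_H$ by one for the demands that are furthest from being met. We view such a demand from both sides, and call each orientation $p=(s_p,t_p)$ an \emph{end}. A minimum cut of $H$ with $s_p$ inside and $t_p$ outside is \emph{tight} for $p$. The task of a step is to buy an edge across every tight cut.

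The \emph{weight} of a cut is the number of terminals inside it. Suppose that all tight cuts have weight at least $W$, and call a cut \emph{small} if its weight is less than $3W/2$. One level of the algorithm eliminates the small tight cuts, so $O(\log\tau)$ levels complete a step.

\medskip
\begin{algorithm}[H]
\caption{NetworkDesign$(G,c,r)$}\label{alg:main}
$H\gets\emptyset$.\\
\For{$j=k,k-1,\dots,1$}{
 \For{$i=0,1,\dots,\lceil\log_{3/2}\tau\rceil$}{
  Let $\Pc$ contain both orientations of each demand with $\lambda_H(s,t)=r(s,t)-j$.\\
  $H\gets H\cup\Grow(H,\Pc,(3/2)^i)$.
 }
}
\Return{$H$.}
\end{algorithm}

\subsection{Analysis of the Framework}

We call the input $(H,\Pc,W)$ of a level a \emph{stage}. A \emph{fractional cover} of a stage puts total value at least $1$ on the unbought edges across each tight cut. Theorem~\ref{thm:main} follows quickly from the next statement.

\begin{theorem}[Key Technical Theorem]\label{thm:key}
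Given a stage $(H,\Pc,W)$ that has a fractional cover, the procedure $\Grow$ runs in deterministic polynomial time and returns a set $J\subseteq E\setminus H$ that crosses every small tight cut. For every fractional cover $z$,
\[
c(J)\le O\big(k\cdot\min\{k,d\}\cdot\log\tau\big)\cdot c(z).
\]
\end{theorem}

\subsection{Overview of the Key Technical Theorem}

Let $C_p$ be the least tight cut of the end $p$, and let $M_p$ be the union of its small tight cuts. Both are tight, so each has fewer than $k$ boundary vertices.

\paragraph{Warm-Up: The First Level.}
When $W=1$, the only terminal inside a small tight cut of $p$ is $s_p$. The same is then true of $M_p$. Hence a terminal on the boundary of \emph{any} small tight cut of $p$ lies on the boundary of $M_p$. There may be exponentially many such cuts, but a sample that avoids this one boundary is good for all of them. We therefore need a union bound over the ends only, and $O(k^2\log\tau)$ samples suffice.

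\paragraph{Later Levels.}
For larger $W$, the cut $M_p$ may contain many terminals, and they can appear on the boundaries of smaller tight cuts in many combinations. The weight threshold still forces some structure, because a small cut has no room for two disjoint tight cuts. We use this to split the sampled ends into \emph{bundles}. Ends in the same bundle have heavily overlapping least cuts, while cuts from different bundles can be pulled apart.

Within a bundle, only one kind of terminal obstructs uncrossing. It belongs to an end $q$ all of whose tight cuts also separate $s_p$ from $t_p$. Such terminals are met in an almost linear order as the tight cuts of $p$ grow. As a result, those on any one boundary fit into one of polynomially many sets of size $O(k)$. This is the \emph{Container Lemma} (Lemma~\ref{lem:container}).

\paragraph{Paying for One Sample.}
The unobstructed cuts of a bundle generate a family that is closed under union and intersection, and one shortest path crosses all of its members. Truncated distances give one potential function per bundle. We show that these potentials together stretch each edge by at most twice its cost (the \emph{Collective Potential Lemma}, Lemma~\ref{lem:collective}). So a whole sample costs $O(c(z))$, which is the \emph{One-Round Lemma} (Lemma~\ref{lem:round}).

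\subsection{Organization}

Section~\ref{sec:prelim} fixes notation and collects the uncrossing rules. Section~\ref{sec:alg} describes $\Grow$ and proves Theorems~\ref{thm:key} and~\ref{thm:main}, assuming the Container Lemma and the One-Round Lemma. Section~\ref{sec:container} proves the Container Lemma, Section~\ref{sec:collective} the Collective Potential Lemma, and Section~\ref{sec:round} the One-Round Lemma.

\section{Preliminaries}\label{sec:prelim}

\subsection{Cuts and the Linear Program}\label{sec:lp}

A \emph{cut} (also known as a biset) is a pair $A=(A^-,A^+)$ with $A^-\subseteq A^+\subseteq V$. Its \emph{boundary} is $\partial A=A^+\setminus A^-$. A vertex is \emph{inside} $A$ if it is in $A^-$, and \emph{outside} $A$ if it is not in $A^+$. We call $A$ an $(s,t)$-cut if $s$ is inside and $t$ is outside. An edge \emph{crosses} $A$ if it joins a vertex inside to a vertex outside, and $\delta(A)$ is the set of such edges. A set of edges crosses $A$ if one of its members does. For $H\subseteq E$, let
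\[
\kappa_H(A)=|\partial A|+|\delta(A)\cap H|.
\]

Union, intersection and containment of cuts are taken coordinatewise. We also put
\[
\bar A=(V\setminus A^+,\,V\setminus A^-),\qquad A\setminus B=A\cap\bar B=(A^-\setminus B^+,\,A^+\setminus B^-).
\]
Note that $\partial\bar A=\partial A$ and $\delta(\bar A)=\delta(A)$, and that an edge crossing $A\setminus B$ crosses $A$ or $B$.

Let $\hat V$ consist of two \emph{nodes} $v^-,v^+$ for each vertex $v$. We identify a cut $A$ with the node set $\{v^-:v\in A^-\}\cup\{v^+:v\in A^+\}$. Consider the network on $\hat V$ with arcs $v^-\to v^+$ of infinite capacity, unit arcs $v^+\to v^-$, and unit arcs $u^-\to v^+$ and $v^-\to u^+$ for each $uv\in H$. The node sets of finite outgoing capacity are exactly the cuts, and that capacity is $\kappa_H$. This gives three standard facts.
\begin{itemize}
\item (Menger's theorem.) $\lambda_H(s,t)$ is the minimum of $\kappa_H$ over all $(s,t)$-cuts.
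\item Each of $\kappa_H(A\cap B)+\kappa_H(A\cup B)$ and $\kappa_H(A\setminus B)+\kappa_H(B\setminus A)$ is at most $\kappa_H(A)+\kappa_H(B)$. The first bound is submodularity, and the second is the first applied to $A$ and $\bar B$.
\item One maximum flow finds the least minimum $(s,t)$-cut that contains a given set of nodes, or shows that there is none.
\end{itemize}

The quantity $\LP$ is the minimum of $c(x)=\sum_ec_ex_e$ over $x\in[0,1]^E$, subject to
\[
x(\delta(A))\ge r(s,t)-|\partial A|\qquad\text{for every demand $\{s,t\}$ and every $(s,t)$-cut $A$.}
\]
By Menger's theorem, $\LP$ is at most the optimal cost.

\subsection{Stages and Tight Cuts}

An \emph{end} is an ordered pair $p=(s_p,t_p)$ whose two vertices form a demand. Its \emph{reverse} is $\bp=(t_p,s_p)$, and a \emph{$p$-cut} is an $(s_p,t_p)$-cut. Given $H$, we write $\ell_p=\lambda_H(s_p,t_p)$, and we say that a $p$-cut $A$ is \emph{tight for $p$} if $\kappa_H(A)=\ell_p$. The \emph{weight} $w(A)$ is the number of terminals inside $A$.

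\begin{definition}
A \emph{stage} is a triple $(H,\Pc,W)$, where $H\subseteq E$, $W\ge1$, and $\Pc$ is a set of ends closed under reversal, such that:
\begin{enumerate}
\item $\ell_p\le k-1$ for every $p\in\Pc$;
\item every cut that is tight for some $p\in\Pc$ has weight at least $W$.
\end{enumerate}
Within a stage, ``end'' means a member of $\Pc$, and ``tight'' means tight for some end. A cut is \emph{small} if its weight is less than $3W/2$. A \emph{fractional cover} is a vector $z\in\mathbb R_{\ge0}^{E}$, equal to zero on $H$, with $z(\delta(A))\ge1$ for every tight cut $A$.
\end{definition}

The values $\ell_p$ may differ from end to end. For the rest of this section, fix a stage.

\begin{lemma}[Uncrossing Rules]\label{lem:uncross}
Let $A$ be tight for $p$ and let $B$ be tight for $q$.
\begin{enumerate}
\item[(U1)] If $s_q\in A^-$ and $t_p\notin B^+$, then $A\cap B$ is tight for $q$ and $A\cup B$ is tight for $p$.
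\item[(U2)] If $s_q\notin A^+$ and $s_p\notin B^+$, then $A\setminus B$ is tight for $p$ and $B\setminus A$ is tight for $q$.
\item[(U3)] If $t_q\in A^-$ and $t_p\in B^-$, then $A\setminus B$ is tight for $\bq$ and $B\setminus A$ is tight for $\bp$.
\item[(U4)] If $A$ is a $q'$-cut for some $q'\in\{q,\bq\}$, and $B$ is a $p$-cut or a $\bp$-cut, then $A$ is tight for $q'$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (U1)--(U3), the hypothesis makes each of the two new cuts a cut for the stated end. Their $\kappa_H$-values are thus at least $\ell_p$ and $\ell_q$, in some order, and they sum to at most $\ell_p+\ell_q$. So both are tight. In (U4), the two assumptions give $\ell_p\ge\ell_q$ and $\ell_q\ge\ell_p$.
\end{proof}

By (U1) with $q=p$, the cuts that are tight for $p$ are closed under union and intersection. Let $C_p$ be the least of them and $D_p$ the greatest, so that $D_p=\overline{C_{\bp}}$. We call $p$ \emph{active} if $C_p$ is small. In that case, $M_p$ denotes the union of all small cuts that are tight for $p$. It is tight for $p$, and every vertex inside $M_p$ is inside one of these small cuts. To compute $M_p$, find for each node the least cut tight for $p$ that contains it, and take the union of the small ones.

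\begin{lemma}\label{lem:absorb}
Let $p$ and $q$ be ends.
\begin{enumerate}
\item (Absorption.) If $A$ is tight for $p$, $s_q\in A^-$ and $t_p\notin C_q^+$, then $C_q\subseteq A$.
\item (Overlap.) If $C_p^-\cap C_q^-\ne\emptyset$, then $s_q\in C_p^+$ or $s_p\in C_q^+$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first part, $A\cap C_q$ is tight for $q$ by (U1), so it contains $C_q$. If the conclusion of the second part fails, then $C_p\setminus C_q$ is tight for $p$ by (U2). It then contains $C_p$, so $C_p^-\cap C_q^+=\emptyset$.
\end{proof}

\section{Network Design by Vertex Sampling}\label{sec:alg}

Fix a stage that has a fractional cover. For each end $p$, define
\[
X_p=\partial C_p\cup\partial D_p\cup\partial M_p\cup\partial M_{\bp},\qquad
Q_p=\{\,s_q:\ q\in\Pc,\ s_p\in C_q^-,\ t_p\notin C_q^+\,\}.
\]
Here $\partial M_p$ is read as empty if $p$ is not active, and likewise for $\bp$. We have $X_p=X_{\bp}$, $|X_p|\le4k$ and $s_p,t_p\notin X_p$. A set $S\subseteq V$ \emph{isolates} $p$ if $s_p,t_p\in S$ and $S\cap X_p=\emptyset$.

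The set $Q_p\cup Q_{\bp}$ contains all terminals that can obstruct uncrossing for $p$. The following two lemmas say that it is enough to avoid these terminals, and that they are easy to avoid.

\begin{lemma}[One-Round Lemma]\label{lem:round}
Given $S\subseteq V$, one can compute in polynomial time a set $J_S\subseteq E\setminus H$ with the following properties.
\begin{enumerate}
\item $c(J_S)\le16\,c(z)$ for every fractional cover $z$.
\item Let $B$ be a small cut that is tight for $p$. If $S$ isolates $p$ and $S\cap\partial B\cap(Q_p\cup Q_{\bp})=\emptyset$, then $J_S$ crosses $B$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Container Lemma]\label{lem:container}
For each end $p$, one can compute in polynomial time a family $\Yc_p$ of at most $\tau$ subsets of $V\setminus\{s_p,t_p\}$, each of size at most $4k$, with the following property. For every cut $B$ that is tight for $p$, some $Y\in\Yc_p$ contains $\partial B\cap Q_p$.
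\end{lemma}

\subsection{Vertex-Sampling Algorithm}

A \emph{test} is a triple $(p,Y,Y')$ with $p$ active, $Y\in\Yc_p$ and $Y'\in\Yc_{\bp}$. There are at most $\tau^4$ tests. A set $S$ \emph{passes} the test if it contains $s_p$ and $t_p$ and avoids $X_p\cup Y\cup Y'$. Let
\[
\gamma=\max\Big\{\frac1{576k^2},\ \frac1{48kd}\Big\}.
\]

\begin{claim}\label{clm:sample}
Given any set of tests, one can find in deterministic polynomial time a set $S$ that passes at least a $\gamma$ fraction of them.
\end{claim}
\begin{proof}
Each test forbids at most $12k$ vertices, none of which is $s_p$ or $t_p$. We use the bound $(1-1/m)^m\ge1/4$ for $m\ge2$. If each vertex is sampled independently with probability $1/(12k)$, a test is passed with probability at least $1/(576k^2)$.

Alternatively, sample each demand independently with probability $1/(12kd)$, and let $S$ be the union of the sampled pairs. At most $12kd$ demands meet the forbidden set, and $\{s_p,t_p\}$ is not one of them. So the test is passed with probability at least $1/(48kd)$.

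In both cases, we have bounded the probability of an event that prescribes the values of some independent bits. The method of conditional expectations therefore applies.
\end{proof}

\begin{algorithm}[H]
\caption{$\Grow(H,\Pc,W)$}\label{alg:grow}
\Input{A stage that has a fractional cover.}
\Output{A set of edges that crosses every small tight cut.}
Compute all tests, and let $J\gets\emptyset$.\\
\While{some test remains}{
 Find a set $S$ that passes at least a $\gamma$ fraction of the remaining tests.\\
 Let $J\gets J\cup J_S$, and discard the tests that $S$ passes.
}
\Return{$J$.}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
The loop runs at most $1+4\gamma^{-1}\ln\tau=O(k\min\{k,d\}\log\tau)$ times, and each iteration costs at most $16\,c(z)$.

Let $B$ be a small cut that is tight for $p$. Then $p$ is active, and $\bar B$ is tight for $\bp$ and has the same boundary as $B$. By the Container Lemma, there are $Y\in\Yc_p$ and $Y'\in\Yc_{\bp}$ with $\partial B\cap(Q_p\cup Q_{\bp})\subseteq Y\cup Y'$. Some chosen set $S$ passes the test $(p,Y,Y')$. By the One-Round Lemma, $J_S$ crosses $B$.
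\end{proof}

\subsection{From One Level to the Whole Network}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $x$ be an optimal solution of the linear program. We show by induction that at the start of step $j$ of Algorithm~\ref{alg:main}, every demand has $\lambda_H(s,t)\ge r(s,t)-j$. This is trivial for $j=k$.

Consider a call to $\Grow$ during step $j$. Each $p\in\Pc$ has $\ell_p=r(s_p,t_p)-j\le k-1$. If $A$ is tight for $p$, then, since $x\le1$,
\[
x(\delta(A)\setminus H)\ \ge\ r(s_p,t_p)-|\partial A|-|\delta(A)\cap H|\ =\ j .
\]
Hence the restriction of $x/j$ to $E\setminus H$ is a fractional cover, and its cost is at most $\LP/j$.

Next, we check that in iteration $i$ all tight cuts have weight at least $(3/2)^i$, so that the input to $\Grow$ is a stage. For $i=0$ this holds because every $p$-cut has $s_p$ inside. Within a step, $\Pc$ can only shrink, and $\ell_p$ is unchanged for the ends that remain. So a cut that is tight after iteration $i$ was tight before it, and is crossed by no edge bought in it. By Theorem~\ref{thm:key}, its weight is at least $(3/2)^{i+1}$.

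After the last iteration, a tight cut would have weight greater than $\tau$. Thus no demand has $\lambda_H(s,t)=r(s,t)-j$ any more, which completes the induction. After step $j=1$, the set $H$ is feasible. Its cost is at most
\[
\sum_{j=1}^kO(\log\tau)\cdot O\big(k\min\{k,d\}\log\tau\big)\cdot\frac{\LP}{j}
=O\big(k\min\{k,d\}\log k\log^2\tau\big)\cdot\LP .
\]
Feasibility implies $k\le|E|$ when $k$ is the largest requirement, so the running time is polynomial.
\end{proof}

\section{Proof of the Container Lemma}\label{sec:container}

Fix an end $p$, and let $Q=Q_p\setminus C_p^-$. The set $Q$ contains neither $s_p$ nor $t_p$. If $B$ is tight for $p$, then $C_p\subseteq B$, and so $\partial B\cap Q_p\subseteq Q$. We attach two cuts to each $u\in Q$.
\begin{itemize}
\item Choose one end $q$ with $s_q=u$, $s_p\in C_q^-$ and $t_p\notin C_q^+$, and let $C(u)=C_q$.
\item Let $U(u)$ be the union of all cuts that are tight for $p$ and do not have $u$ inside. One such cut is $C_p$. Thus $U(u)$ is tight for $p$, and $u\notin U(u)^-$.
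\end{itemize}
The cut $U(u)$ is the complement of the least cut tight for $\bp$ that contains the node $u^+$, so it can be computed in polynomial time. Put $N(u)=\partial C(u)\cup\partial U(u)$, a set of at most $2(k-1)$ vertices.

\begin{claim}\label{clm:clique}
Let $B$ be tight for $p$, and let $u,v\in\partial B\cap Q$ be distinct. Then $u\in N(v)$ or $v\in N(u)$.
\end{claim}
\begin{proof}
Both $C(u)$ and $C(v)$ have $s_p$ inside. By the overlap part of Lemma~\ref{lem:absorb}, we may assume that $u\in C(v)^+$. If $u\in\partial C(v)$, we are done, so suppose that $u\in C(v)^-$.

Since $u$ is not inside $B$, we have $B\subseteq U(u)$, and hence $v\in U(u)^+$. If $v$ were inside $U(u)$, absorption would give $C(v)\subseteq U(u)$, because $t_p\notin C(v)^+$. This would put $u$ inside $U(u)$, which is false. So $v\in\partial U(u)\subseteq N(u)$.
\end{proof}

Form a graph on $Q$ by joining $u$ and $v$ whenever $u\in N(v)$ or $v\in N(u)$. Any $m$ vertices span at most $2(k-1)m$ edges. By repeatedly removing a vertex of minimum degree, we can order $Q$ so that each vertex has at most $4(k-1)$ later neighbors.

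Let $\Yc_p$ consist of the empty set and, for each $u\in Q$, the set formed by $u$ and its later neighbors. These are at most $\tau$ sets of size at most $4k$. By Claim~\ref{clm:clique}, $\partial B\cap Q_p$ is a clique. If it is nonempty, it lies in the set of its first vertex. This proves Lemma~\ref{lem:container}.\qed

\section{From Separated Rings to Collective Potentials}\label{sec:collective}

A \emph{ring} is a nonempty family of tight cuts that is closed under union and intersection. Its members may be tight for different ends. Two rings $\Rc,\Rc'$ are \emph{separated} if $A\setminus B\in\Rc$ and $B\setminus A\in\Rc'$ for all $A\in\Rc$ and $B\in\Rc'$. As input to an algorithm, a ring is given by listing, for each node, the least member that contains it, if there is one.

\begin{lemma}[Collective Potential Lemma]\label{lem:collective}
Given pairwise separated rings $\Rc_1,\dots,\Rc_m$, one can compute in polynomial time a set $J\subseteq E\setminus H$ that crosses all of their members and satisfies $c(J)\le8\,c(z)$ for every fractional cover $z$.
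\end{lemma}

\paragraph{One Ring and One Path.}
For each $i$, build a digraph on $\hat V\cup\{\sigma,\omega\}$. Its \emph{free arcs} have length zero and are of three kinds.
\begin{itemize}
\item There is an arc from $\sigma$ to each node of the least member of $\Rc_i$.
\item If a node $a$ lies in some member, there is an arc from $a$ to each node of the least member containing $a$.
\item If a node $a$ lies in no member, there is an arc from $a$ to $\omega$.
\end{itemize}
In addition, each edge $e=uv\in E\setminus H$ gives arcs $u^-\to v^+$ and $v^-\to u^+$ of length $c_e$.

A set $A\subseteq\hat V$ is a member of $\Rc_i$ if and only if no free arc leaves $A\cup\{\sigma\}$. Members clearly have this property. Conversely, a set with this property is nonempty and is the union of the least members containing its nodes. Moreover, an edge of $E\setminus H$ crosses a member $A$ exactly when one of its two arcs leaves $A$.

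Let $d_i(a)$ be the distance from $\sigma$ to $a$, and let $\rho_i=d_i(\omega)$. When $d_i(a)$ is finite, let $J_i(a)$ be the set of edges whose arcs are used by a fixed shortest path to $a$. Then $c(J_i(a))\le d_i(a)$.

\begin{claim}\label{clm:path}
\begin{enumerate}
\item Every member of $\Rc_i$ that is not crossed by $J_i(a)$ contains $a$. In particular, $J_i(\omega)$ crosses all members.
\item If $F\subseteq E\setminus H$ crosses all members of $\Rc_i$, then $\rho_i\le2\,c(F)$.
\item For $0\le\theta<\rho_i$, the set $\{a\in\hat V:d_i(a)\le\theta\}$ is a member of $\Rc_i$.
\end{enumerate}
\end{claim}
\begin{proof}
If a member $A$ does not contain $a$, the path to $a$ leaves $A\cup\{\sigma\}$, and it cannot do so by a free arc. This gives the first part.

For the second part, consider the nodes reachable from $\sigma$ by free arcs and arcs of $F$. If $\omega$ were unreachable, these nodes would form a member not crossed by $F$. So there is a simple path to $\omega$, and it uses each of the two arcs of an edge at most once.

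For the third part, no free arc leaves the given set together with $\sigma$.
\end{proof}

A fractional cover exists, so $E\setminus H$ crosses all tight cuts and each $\rho_i$ is finite. We output $J=\bigcup_iJ_i(\omega)$. It remains to show that $\sum_i\rho_i\le8\,c(z)$.

\paragraph{Disjoint Balls.}
Let $N_i=\{v\in V:d_i(v^-)<\rho_i/4\}$.

\begin{claim}\label{clm:balls}
The sets $N_1,\dots,N_m$ are pairwise disjoint.
\end{claim}
\begin{proof}
Suppose that $v\in N_i\cap N_j$, where $i\ne j$ and $\rho_j\le\rho_i$. Put $F_i=J_i(v^-)$ and $F_j=J_j(v^-)$. Then $c(F_j)<\rho_j/4$ and $c(F_i\cup F_j)<\rho_i/2$. By the second part of Claim~\ref{clm:path}, some $B\in\Rc_j$ is not crossed by $F_j$, and some $A\in\Rc_i$ is not crossed by $F_i\cup F_j$. By the first part, $v\in A^-$.

The rings are separated, so $B\setminus A\in\Rc_j$. The set $F_j$ crosses neither $A$ nor $B$, and hence does not cross $B\setminus A$. By the first part again, $v\in(B\setminus A)^-=B^-\setminus A^+$. This contradicts $v\in A^-$.
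\end{proof}

\paragraph{Proof of the Collective Potential Lemma.}
Define the potential $\phi_i(a)=\min\{d_i(a),\rho_i/4\}$. The \emph{stretch} of an edge $e=uv\in E\setminus H$ under $\phi_i$ is
\[
\Delta_i(e)=\big(\phi_i(v^+)-\phi_i(u^-)\big)_++\big(\phi_i(u^+)-\phi_i(v^-)\big)_+ ,
\]
where $y_+=\max\{y,0\}$. The first term is at most $c_e$, and it vanishes unless $u\in N_i$. The second term is at most $c_e$, and it vanishes unless $v\in N_i$. By Claim~\ref{clm:balls}, the collective stretch satisfies $\sum_i\Delta_i(e)\le2c_e$.

For each $\theta\in[0,\rho_i/4)$, the level set $\{a\in\hat V:\phi_i(a)\le\theta\}$ is a tight cut by Claim~\ref{clm:path}, so the edges crossing it have $z$-value at least $1$. An edge $e$ crosses these level sets for a set of values $\theta$ of measure at most $\Delta_i(e)$. Integrating over $\theta$ and summing over $i$ gives
\[
\sum_i\frac{\rho_i}{4}\ \le\ \sum_{e\in E\setminus H}z_e\sum_i\Delta_i(e)\ \le\ 2\,c(z).
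\]
This proves Lemma~\ref{lem:collective}.\qed

\section{Proof of the One-Round Lemma}\label{sec:round}

Fix $S$, and let $\Kc$ be the set of active ends that $S$ isolates. If $p\in\Kc$ and $\bp$ is active, then $\bp\in\Kc$. Isolation gives the following property, which we use throughout:
\begin{equation}\label{eq:clean}
\text{for all }p,q\in\Kc,\text{ neither $s_q$ nor $t_q$ lies on the boundary of $C_p$, $M_p$ or $D_p$.}
\end{equation}
So each of these terminals is either inside or outside each of these cuts. Our plan is to divide $\Kc$ into two halves, and each half into bundles that generate pairwise separated rings.

\subsection{Regions and Bundles}

For $p,q\in\Kc$, write $p\approx q$ if $w(C_p\cap C_q)\ge W$.

\begin{claim}\label{clm:dichotomy}
If $p,q\in\Kc$ and $p\not\approx q$, then $w(C_p\cap C_q)<W/2$.
\end{claim}
\begin{proof}
Apply Lemma~\ref{lem:uncross} to $C_p$ and $C_q$. Rule (U1) applies in neither order, since otherwise $C_p\cap C_q$ would be tight and have weight at least $W$. If (U2) or (U3) applies, then $C_p\setminus C_q$ is tight. In that case $w(C_p\cap C_q)\le w(C_p)-W<W/2$, as desired.

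Suppose that none of these rules applies, and recall \eqref{eq:clean}. As (U2) fails, we may assume by symmetry that $s_q\in C_p^-$. As (U1) fails, $t_p\in C_q^-$. As (U3) fails, $t_q\notin C_p^+$. As (U1) fails in the other order, $s_p\notin C_q^+$. Now $C_p$ is a $q$-cut and $C_q$ is a $\bp$-cut. By (U4), $C_p$ is tight for $q$, so $C_q\subseteq C_p$. This puts $t_p$ inside $C_p$, a contradiction.
\end{proof}

\begin{claim}\label{clm:equiv}
The relation $\approx$ is an equivalence relation on $\Kc$. If $p,q\in\Kc$ and some small cut contains both $C_p$ and $C_q$, then $p\approx q$.
\end{claim}
\begin{proof}
Two cuts of weight at least $W$ within a small cut have an intersection of weight more than $W/2$. Together with Claim~\ref{clm:dichotomy}, this gives the second statement. If $p\approx q\approx q'$, the same observation applies to $C_p\cap C_q$ and $C_{q'}\cap C_q$ within $C_q$, and gives $p\approx q'$. Reflexivity and symmetry are clear.
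\end{proof}

We call the equivalence classes \emph{regions}, and order them arbitrarily. The ends $p$ and $\bp$ never share a region, because no vertex is inside both $C_p$ and $C_{\bp}$. Let $\Kc_1$ consist of the ends $p\in\Kc$ such that either $\bp$ is not active, or the region of $p$ precedes the region of $\bp$. Let $\Kc_2=\Kc\setminus\Kc_1$. We call $\Kc_1$ and $\Kc_2$ the \emph{halves}. A \emph{bundle} is a nonempty intersection of a region with a half.

\begin{claim}\label{clm:facing}
If $p$ and $q$ lie in the same half, then $t_q\notin M_p^+$ or $t_p\notin M_q^+$.
\end{claim}
\begin{proof}
Suppose not. By \eqref{eq:clean}, $t_q\in M_p^-$ and $t_p\in M_q^-$. Take a small cut $A$ that is tight for $p$ and has $t_q$ inside. By (U3), $A\setminus M_q$ is tight for $\bq$, so $C_{\bq}\subseteq A$. Hence $\bq$ is active, and $\bq\approx p$ by Claim~\ref{clm:equiv}. Symmetrically, $\bp$ is active and $\bp\approx q$. The regions of $p,\bp$ are therefore those of $q,\bq$ in the opposite order. So $p$ and $q$ lie in different halves, a contradiction.
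\end{proof}

The next two claims describe how ends interact across bundles and within a bundle.

\begin{claim}[Different bundles]\label{clm:diff}
If $p$ and $q$ lie in different bundles of the same half, then $s_q\notin M_p^+$.
\end{claim}
\begin{proof}
Suppose not. By \eqref{eq:clean}, some small cut $A$ that is tight for $p$ has $s_q$ inside. If $t_p\notin C_q^+$, absorption gives $C_q\subseteq A$. Then $p\approx q$ by Claim~\ref{clm:equiv}, which is false.

So $t_p\in C_q^-\subseteq M_q^-$. By Claim~\ref{clm:facing}, $t_q\notin M_p^+$. Thus $t_q$ is outside both $A$ and $C_p$, and $A$ is a $q$-cut. If $s_p\in C_q^-$, absorption with the roles of $p$ and $q$ exchanged gives $C_p\subseteq C_q$, and again $p\approx q$. Hence $s_p\notin C_q^+$, and $C_q$ is a $\bp$-cut. By (U4), $A$ is tight for $q$, so $C_q\subseteq A$. This puts $t_p$ inside $A$, a contradiction.
\end{proof}

\begin{claim}[Same bundle]\label{clm:same}
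Let $p$ and $q$ lie in the same bundle. Then:
\begin{enumerate}
\item[(a)] $s_q\in C_p^-$ or $s_p\in C_q^-$.
\end{enumerate}
If in addition $t_q\in M_p^+$, then:
\begin{enumerate}
\item[(b)] $t_p\notin D_q^+$;
\item[(c)] every small cut $A$ that is tight for $p$ and has $t_q\in A^-$ also has $s_q\in A^+$;
\item[(d)] $D_q\subsetneq D_p$.
\end{enumerate}
\end{claim}
\begin{proof}
Part (a) follows from the overlap part of Lemma~\ref{lem:absorb} and \eqref{eq:clean}.

Now let $t_q\in M_p^+$. By \eqref{eq:clean}, there is a small cut that is tight for $p$ and has $t_q$ inside. Let $A$ be any such cut. It contains $C_p\cap C_q$, which has weight at least $W$. Since $w(A)<2W$,
\begin{equation}\label{eq:noroom}
\text{there is no tight cut $Z\subseteq A$ with $Z^-\cap C_q^-=\emptyset$.}
\end{equation}

If $t_p\in D_q^-$, then $Z=A\setminus D_q$ is tight by (U3), contradicting \eqref{eq:noroom}. With \eqref{eq:clean}, this proves (b).

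Suppose that $s_q\notin A^+$, so that $A$ is a $\bq$-cut. Then $s_q\notin C_p^-$, and (a) gives $s_p\in C_q^-$. Together with (b), this makes $C_q$ a $p$-cut. By (U4), $A$ is tight for $\bq$. So $Z=C_{\bq}\subseteq A$, contradicting \eqref{eq:noroom}. This proves (c).

By (c), $s_q\in A^+\subseteq D_p^+$, so $s_q\in D_p^-$ by \eqref{eq:clean}. Using (b), rule (U1) shows that $D_p\cup D_q$ is tight for $p$. Hence $D_q\subseteq D_p$. The containment is strict because $t_q$ is inside $D_p$ and outside $D_q$.
\end{proof}

\subsection{The Ring of a Bundle}

Let $\beta$ be a bundle. Call a cut $A$ \emph{consistent} with $\beta$ if
\[
t_q\in A^+\ \Longrightarrow\ s_q\in A^-\qquad\text{for every }q\in\beta .
\]
Unions and intersections of consistent cuts are consistent. A \emph{generator} of $\beta$ is a small consistent cut that is tight for some end in $\beta$. Let $\Rc_\beta$ be the family of all unions of one or more generators. We ignore bundles that have no generator.

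\begin{claim}\label{clm:two}
Let $p,q\in\beta$. Let $A$ be tight for $p$, and let $B$ be consistent and tight for $q$. If $t_q\notin A^+$, then each of $A\cap B$ and $A\cup B$ is tight for $p$ or for $q$.
\end{claim}
\begin{proof}
If $s_p\in B^-$, apply (U1) with the roles of $(A,p)$ and $(B,q)$ exchanged. Otherwise, consistency gives $t_p\notin B^+$. Also $s_p\notin C_q^-$, so $s_q\in C_p^-\subseteq A^-$ by Claim~\ref{clm:same}(a). Now (U1) applies as stated.
\end{proof}

\begin{claim}\label{clm:ring}
The generators of $\beta$ are closed under intersection. The family $\Rc_\beta$ is a ring, and each of its members is tight for an end in $\beta$.
\end{claim}
\begin{proof}
Let $A_1,\dots,A_m$ be generators, where $A_i$ is tight for $q_i\in\beta$. Order them so that the number of nodes in $D_{q_i}$ is nondecreasing. For $i<j$ we have $t_{q_j}\notin A_i^+$. Indeed, otherwise $t_{q_j}\in M_{q_i}^+$, and Claim~\ref{clm:same}(d) would give $D_{q_j}\subsetneq D_{q_i}$.

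Thus $t_{q_j}$ is outside $A_1\cup\dots\cup A_{j-1}$. By Claim~\ref{clm:two} and induction on $j$, each union $A_1\cup\dots\cup A_j$ is tight for an end in $\beta$.

For $m=2$, Claim~\ref{clm:two} also shows that $A_1\cap A_2$ is tight for an end in $\beta$. This cut is small and consistent, so it is a generator. By distributivity, $\Rc_\beta$ is closed under intersection. It is closed under union by definition.
\end{proof}

\begin{claim}\label{clm:separated}
If $\beta$ and $\beta'$ are different bundles of the same half, then $\Rc_\beta$ and $\Rc_{\beta'}$ are separated.
\end{claim}
\begin{proof}
Let $A\in\Rc_\beta$ be tight for $p\in\beta$. By symmetry and distributivity, it suffices to show that $B\setminus A$ is a generator of $\beta'$ whenever $B$ is one. Let $B$ be tight for $q\in\beta'$.

We have $B^+\subseteq M_q^+$ and $A^+\subseteq\bigcup_{p'\in\beta}M_{p'}^+$. By Claim~\ref{clm:diff}, $s_p\notin B^+$, and $s_{q'}\notin A^+$ for every $q'\in\beta'$. So $B\setminus A$ is tight for $q$ by (U2), and it is small.

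For consistency, let $q'\in\beta'$ with $t_{q'}\in(B\setminus A)^+\subseteq B^+$. Then $s_{q'}\in B^-$, because $B$ is consistent. Since $s_{q'}\notin A^+$, the vertex $s_{q'}$ is inside $B\setminus A$.
\end{proof}

\begin{claim}\label{clm:compute}
Given $\beta$ and a node $a$, the least member of $\Rc_\beta$ containing $a$ can be found in polynomial time, if there is one.
\end{claim}
\begin{proof}
By Claim~\ref{clm:ring}, this member is the least generator containing $a$. For each $p\in\beta$, we find the least consistent cut that is tight for $p$ and contains $a$, as follows. Start with $a$ as the only required node. Compute the least cut $A$ that is tight for $p$ and contains all required nodes, and give up on $p$ if there is none. If some $q\in\beta$ has $t_q\in A^+$ and $s_q\notin A^-$, require the node $s_q^-$ and repeat.

Each required node lies in every consistent cut that is tight for $p$ and contains $a$. So the process is correct, and it stops after at most $\tau+1$ iterations. Among the small cuts found, we return the least one.
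\end{proof}

\subsection{Completing the Proof}

The regions and bundles can be computed from the cuts $C_p$. By Claims~\ref{clm:ring}, \ref{clm:separated} and~\ref{clm:compute}, we may apply the Collective Potential Lemma to the rings of each half. Let $J_S$ be the union of the two resulting edge sets. Then $c(J_S)\le16\,c(z)$ for every fractional cover $z$, and $J_S$ crosses every generator of every bundle.

Now let $B$ be a small cut that is tight for $p$, where $S$ isolates $p$ and
\begin{equation}\label{eq:avoid}
S\cap\partial B\cap(Q_p\cup Q_{\bp})=\emptyset .
\end{equation}
Then $p\in\Kc$. Let $\beta$ be its bundle. We show that $B$ is consistent with $\beta$, and hence is a generator.

Suppose instead that some $q\in\beta$ has $t_q\in B^+$ and $s_q\notin B^-$. Then $s_q\notin C_p^-$, so Claim~\ref{clm:same}(a) gives $s_p\in C_q^-$. Also $t_q\in M_p^+$, so Claim~\ref{clm:same}(b) gives $t_p\notin D_q^+$. Since $C_q\subseteq D_q=\overline{C_{\bq}}$, we obtain
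\[
s_p\in C_q^-,\quad t_p\notin C_q^+\qquad\text{and}\qquad t_p\in C_{\bq}^-,\quad s_p\notin C_{\bq}^+ .
\]
The first two relations say that $s_q\in Q_p$, and the last two say that $t_q\in Q_{\bp}$. Both $s_q$ and $t_q$ lie in $S$.

Finally, either $t_q\in\partial B$ or $t_q\in B^-$. In the second case, Claim~\ref{clm:same}(c) gives $s_q\in B^+$, and so $s_q\in\partial B$. Both cases contradict \eqref{eq:avoid}. Therefore $B$ is a generator, and $J_S$ crosses it. This proves Lemma~\ref{lem:round}.\qed

\end{document}
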